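\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{exple}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ohm}{\texttt{OHM}}
\newcommand{\zoom}{\texttt{Zoom}}
\newcommand{\rootf}{\texttt{Root}}
\newcommand{\osgm}{\texttt{OSGM}}

\title{Superlinear Convergence without Smoothness\\[6pt]
\Large Learning Euler's Identity Online}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
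\maketitle

\begin{abstract}
Quasi-Newton and online scaled gradient methods converge superlinearly by learning the Hessian at the solution, which must exist and be invertible. We show that superlinear convergence needs neither smoothness nor strong convexity. One deterministic method, using only function values and subgradients, minimizes every semialgebraic or subanalytic convex function with bounded level sets to accuracy $\eps$ in $\Ocal((\log\log(1/\eps))^2)$ oracle calls. The constant depends on the function. The minimizer may be degenerate or nonunique, and the optimal value is unknown. In place of a Hessian, the method learns a matrix that describes how the level sets shrink, and Euler's identity makes this a linear learning problem. On nondegenerate maxima of functions with Lipschitz Hessians, the standard model of nonsmooth optimization, a simpler method needs $\Ocal(n^2\log\log(1/\eps))$ calls after an initial phase that is polylogarithmic in the conditioning.
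\end{abstract}

\section{Introduction}\label{sec:intro}

Let $f:\R^n\to\R$ be convex, and suppose an oracle returns $f(x)$ and one subgradient $g\in\partial f(x)$ at any point $x$. Cutting-plane methods find an $\eps$-optimal point in $\Ocal(\log(1/\eps))$ calls. If $f$ is smooth and strongly convex with Lipschitz Hessian, more is possible. The online scaled gradient methods (\osgm) of Gao, Chu, Ye and Udell \cite{osgm1} learn a matrix stepsize, compete with $[\nabla^2f(x^\star)]^{-1}$, and reach error $(C/K)^K$ after $K$ steps. At a kink or a flat minimum, there is no inverse Hessian to compete with. Is there another matrix to learn?

Suppose first that $f$ is homogeneous about its minimizer, with a symmetric matrix $0\preceq A\preceq I$ as exponent:
\[
f(x^\star+t^Au)-f^\star=t\,[f(x^\star+u)-f^\star]\qquad\text{for all }t>0,\ u\in\R^n .
\]
Quadratics have $A=\frac12I$, norms have $A=I$, and $|x_1|+x_2^2+x_3^4$ has $A=\operatorname{Diag}(1,\frac12,\frac14)$. Differentiating at $t=1$ gives Euler's identity
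\begin{equation}\label{eq:euler}
\ip{g}{Ax-b}=f(x)-v,\qquad\text{where }b=Ax^\star,\quad v=f^\star .
\end{equation}
This identity holds for every subgradient, and it is \emph{linear} in the unknowns $(A,b,v)$. Each oracle call therefore supplies one linear equation.

Among the triples that satisfy the equations seen so far, choose one with the smallest $v$. The true triple is a candidate, so $v\le f^\star$. Query a point with $Ax=b$. If the chosen triple satisfies the new equation, then $f(x)=v$ and $x$ is optimal. Otherwise the solution space of the equations loses a dimension. Hence $\Ocal(n^2)$ calls find the minimizer.

Few functions are exactly homogeneous, but many satisfy \eqref{eq:euler} up to a relative error $\delta^c$ at suboptimality $\delta$. A wrong prediction then multiplies a certain determinant by about $\delta^{-c}$, and this determinant cannot exceed $\delta^{-\Ocal(n^2)}$. As a result, $\Ocal(n^2/c)$ calls square the error. This paper makes the argument rigorous and extends it to all subanalytic convex functions.

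\subsection{Contributions}

\paragraph{Superlinear convergence on every subanalytic convex function.}
We give one deterministic method (Theorem~\ref{thm:universal}) whose best iterate after $K$ oracle calls satisfies
\begin{equation}\label{eq:main}
f(x)-f^\star\le\exp\big(-e^{\gamma\sqrt K}\big)\qquad\text{for all large }K
\end{equation}
on every subanalytic convex $f$ with bounded level sets, where $\gamma=\gamma(f)>0$. The class contains all semialgebraic convex functions, finite maxima of analytic convex functions, and the largest eigenvalue of an affine symmetric matrix. We assume no quadratic growth, strict complementarity or uniqueness. On all other convex functions the method keeps the linear rate of the ellipsoid method. The proof rests on a structure theorem: the level sets of a subanalytic convex function are asymptotically self-similar (Theorem~\ref{thm:shape}).

\paragraph{An explicit bound for classical nonsmooth problems.}
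A superlinearly convergent black-box method has been a goal of nonsmooth optimization since the 1970s \cite{ms12}. To our knowledge, none was known for maxima of smooth functions in several variables when every oracle call is counted. Our \emph{online homogeneous model} method (\ohm) converges superlinearly at every nondegenerate partly smooth minimizer. Under the approximate Euler identity above, it needs
\[
\Ocal\big(\tfrac{n^2}{c}\log\log\tfrac1\eps\big)
\]
calls after an explicit initial phase (Theorem~\ref{thm:ohm}). Nondegenerate maxima of functions with Lipschitz Hessians have $c=\frac12$, however many pieces are active.

\paragraph{A matching lower bound.}
Under the same condition, every deterministic method needs $\frac1c\log\log(1/\eps)-\Ocal_c(1)$ calls (Theorem~\ref{thm:lower}). The leading term of {\ohm} is thus optimal in fixed dimension.

\paragraph{Not in this paper.}
We count oracle calls and assume exact arithmetic, including the exact solution of explicit convex subproblems. We report no experiments. The constant $\gamma$ in \eqref{eq:main} is not explicit and can be exponentially small in $n$, or smaller. We do not know whether $\sqrt K$ can be replaced by $K$ for all subanalytic functions.

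\subsection{Notations}

We write $\|\cdot\|$ for the Euclidean or operator norm, $\B$ for the closed unit ball, $\Pi$ for orthogonal projection, and $d_H$ for Hausdorff distance. For a symmetric matrix $A$, $A^\dagger$ is its pseudoinverse and $t^A=e^{(\log t)A}$. The suboptimality of $x$ is $\delta(x)=f(x)-f^\star$, and $\eps_K$ is the smallest suboptimality among the first $K$ queries. Convergence is \emph{superlinear} if $\eps_K^{1/K}\to0$. The oracle may return any subgradient. The following assumption is in force throughout, and $R$ and $G$ are known.
\begin{enumerate}[label=\textbf{A\arabic*:},leftmargin=30pt]
\item $f:\R^n\to\R$ is convex, the set $\{\delta\le1\}$ lies in the interior of $\frac R2\B$, and all subgradients at points of $2R\B$ have norm at most $G$.
\end{enumerate}
Such $R$ and $G$ exist whenever the level sets are bounded. Under \textbf{A1}, the ellipsoid method finds a point with $\delta\le\delta_0$ in $\Ocal(n^2\log(GR/\delta_0))$ calls \cite{ny}.

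\section{Online homogeneous model method}\label{sec:framework}

{\ohm} starts from an anchor $\bar x$ with $\delta(\bar x)\le\delta_0\le\frac12$, which the ellipsoid method provides. Fix a nonzero linear space $\mathcal L$ of symmetric matrices, by default all of them. A \emph{model} is a triple $\theta=(A,b,v)$ in the compact convex set
\[
\Theta_1=\big\{(A,b,v):\ A\in\mathcal L,\ \ bb^\top/R^2\preceq A\preceq I,\ \ f(\bar x)-\delta_0\le v\le f(\bar x)\big\}.
\]
The matrix inequality ensures that $Ah=b$ is solvable and that $\|b\|\le R$. A model has $N=\dim\mathcal L+n+1$ parameters. An oracle answer $(f(x),g)$ defines the \emph{Euler feedback}
\[
\ell_x(\theta)=f(x)-v-\ip{g}{A(x-\bar x)-b},
\]
which is affine in $\theta$.

We borrow the division of labor in \cite{osgm1}. A scheduler proposes a point, a landscape action safeguards it, and an online learner updates the model. The function $\omega$ in Algorithm~\ref{alg:ohm} specifies how much error in \eqref{eq:euler} is tolerated.

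\begin{algorithm}[h]
\caption{Online homogeneous model method (\ohm)}\label{alg:ohm}
\textbf{input:} anchor $\bar x$, accuracy $\delta_0$, modulus $\omega$\\
\For{$k=1,2,\dots$}{
Choose $\theta_k=(A_k,b_k,v_k)\in\Theta_k$ with the smallest $v_k$\\
$x^k=\bar x+A_k^\dagger b_k$\\
\If{$f(x^k)>f(\bar x)+\delta_0$}{
Backtrack to $x^k=\bar x+(A_k+\lambda I)^{-1}b_k$, $\lambda>0$, with $f(x^k)-f(\bar x)\in[\frac{\delta_0}2,\delta_0]$
}
$\Delta_k=f(x^k)-v_k$\\
$\Theta_{k+1}=\{\theta\in\Theta_k:\ |\ell_{x^k}(\theta)|\le\omega(\Delta_k)\Delta_k\}$
}
\end{algorithm}

\paragraph{Structure of the paper.}
Section~\ref{sec:feedback} identifies functions for which some model has small feedback. Section~\ref{sec:learning} analyzes the landscape action and the learner. Section~\ref{sec:algorithms} gives the convergence theorems. Sections~\ref{sec:practical} and~\ref{sec:related} discuss design choices and earlier work. All proofs are in the appendix.

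\section{Feedback design and analysis}\label{sec:feedback}

\subsection{The Euler condition}

\begin{definition}[Euler condition]
Let $\omega$ be positive and nondecreasing. We say that $f$ satisfies the Euler condition with modulus $\omega$ up to level $\bar\delta>0$ if there are a minimizer $x^\star$ and a matrix $A^\star\in\mathcal L$ with $0\preceq A^\star\preceq I$ such that
\[
|\ip{g}{A^\star(x-x^\star)}-\delta(x)|\le\omega(\delta(x))\,\delta(x)
\qquad\text{whenever }0<\delta(x)\le\bar\delta,\ g\in\partial f(x).
\]
\end{definition}

We omit $\bar\delta$ when its value does not matter. The condition holds whenever $f$ has a limit under some anisotropic magnification. For a minimizer $x^\star$ and a symmetric $0\preceq A\preceq I$, define
\begin{equation}\label{eq:blowup}
f_t(u)=\delta(x^\star+t^Au)/t .
\end{equation}

\begin{lem}[Blow-up]\label{lem:blowup}
Suppose $f_t\to f_0$ pointwise as $t\downarrow0$, where $0<f_0(u)<\infty$ for all $u\ne0$. Then the Euler condition holds with $A^\star=A$ and $\omega(t)\to0$. If $|f_t-f_0|=\Ocal(t^c)$ uniformly on each bounded set, then $\omega(t)=\Ocal(t^{c/2})$.
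\end{lem}

The next result covers the usual local models. Following Lewis \cite{lewis}, we call $f$ \emph{partly smooth} at $x^\star$ if there is a $C^2$ manifold $\mathcal M\ni x^\star$ with three properties: $f|_{\mathcal M}$ is $C^2$; the affine hull of $\partial f(x^\star)$ is a translate of the normal space of $\mathcal M$ at $x^\star$; and $\partial f|_{\mathcal M}$ is continuous at $x^\star$. A minimizer is \emph{nondegenerate} if $0\in\operatorname{ri}\partial f(x^\star)$ and $\delta(x)\ge\mu\|x-x^\star\|^2$ near $x^\star$ for some $\mu>0$.

\begin{prop}[Examples]\label{prop:examples}
Let $V=\operatorname{span}\partial f(x^\star)$. The Euler condition holds in each of the following cases.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item The minimizer is sharp, that is, $0\in\operatorname{int}\partial f(x^\star)$. Here $A^\star=I$ and $\omega(t)\to0$.
\item $\delta(x^\star+su)/s^2$ has a finite positive limit as $s\downarrow0$ for every $u\neq0$. Here $A^\star=\frac12I$ and $\omega(t)\to0$.
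\item $f$ is partly smooth at a nondegenerate minimizer. Here $A^\star=\frac12(I+\Pi_V)$ and $\omega(t)\to0$.
\item $f$ is a finite maximum of convex functions with locally Lipschitz Hessians, and its minimizer is nondegenerate. Here $A^\star=\frac12(I+\Pi_V)$ and $\omega(t)=\Ocal(\sqrt t)$.
\end{enumerate}
\end{prop}

Case (iv) does not require the active gradients to be affinely independent.

\subsection{Level sets of subanalytic convex functions}

We call $f$ \emph{subanalytic} if its graph is a subanalytic set. Equivalently, the restriction of $f$ to each ball is definable in the structure $\R_{\rm an}$ \cite{vdm}. For such a function, a scaling matrix always exists.

\begin{thm}[Limit shape]\label{thm:shape}
Let $f$ be subanalytic, let $x^\star$ be any minimizer, and put $S_t=\{h:\delta(x^\star+h)\le t\}$. There are a symmetric matrix $A$ with rational eigenvalues in $[0,1]$, a compact convex set $S\ni0$ with nonempty interior, and $c>0$ such that
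\[
d_H(t^{-A}S_t,\,S)=\Ocal(t^c)\qquad\text{as }t\downarrow0 .
\]
\end{thm}

We will use the theorem in terms of epigraphs. Let $E_t$ be the epigraph of $f_t$, and let $E_0$ be the closure of $\bigcup_{s>0}(s^AS\times\{s\})$. The section of $E_t$ at height $s>0$ is $s^A(st)^{-A}S_{st}$. Hence, for each fixed $\lambda$,
\begin{equation}\label{eq:sections}
\sup_{0<s\le\lambda}d_H\big(\{f_t\le s\},\,s^AS\big)=\Ocal(t^c).
\end{equation}
So $E_0$ is a closed convex epigraph with nonempty interior, and it is invariant under $(u,s)\mapsto(\lambda^Au,\lambda s)$ for $\lambda>0$. Within any bounded region, each point of $E_t$ is $\Ocal(t^c)$-close to $E_0$, and conversely.

\begin{prop}[Balanced minimizers]\label{prop:balanced}
Let $f$ be subanalytic with a unique minimizer, and suppose $\delta(x^\star-h)\le C\delta(x^\star+h)$ for all small $h$. Then the Euler condition holds with $\omega(t)=\Ocal(t^c)$ for some $c>0$. This applies to every convex polynomial with a unique minimizer.
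\end{prop}

\begin{exple}[Limitation of the Euler condition]\label{ex:wall}
For $f(x)=\max\{-x,x^2\}$, the right side of the minimizer requires $A^\star=\frac12$ and the left side requires $A^\star=1$. No modulus tending to zero is possible. Theorem~\ref{thm:shape} still holds, with $A=\frac12$ and $S=[0,1]$: the left branch becomes a vertical wall of $E_0$. Section~\ref{sec:zoom} handles such walls.
\end{exple}

\section{Landscape action and online learning}\label{sec:learning}

In this section, $f$ satisfies the Euler condition up to level $2\delta_0$ with the modulus given to \ohm. We may assume that no query is exactly optimal. Put
\[
\theta^\star=(A^\star,\,A^\star(x^\star-\bar x),\,f^\star),\qquad M=5\sqrt n\,GR,\qquad\Lambda=\log(M/\delta_0).
\]

\subsection{Feedback and progress}

A proposal can fall outside the region where the Euler condition holds. Backtracking returns to that region and still exposes the error of the model.

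\begin{lem}[Feedback and progress]\label{lem:progress}
Each backtracking step takes at most $\Lambda/\log2$ oracle calls. Moreover, $\theta^\star\in\Theta_k$ for all $k$, and
\[
\delta(x^k)\le\Delta_k\le2\delta_0,\qquad\ell_{x^k}(\theta_k)\ge\Delta_k .
\]
\end{lem}

Thus $\Delta_k$ is a computable bound on the suboptimality. The current model also violates the new constraint by a factor of at least $1/\omega(\Delta_k)$.

\subsection{Mistake bound}

A linear learner cannot make many mistakes of this size.

\begin{lem}[Mistake bound]\label{lem:mistakes}
Let $0<a\le a'\le2\delta_0$, and suppose $\tau=\omega(a')\le(4N)^{-2}$. The number of iterations with $a\le\Delta_k\le a'$ is at most
\[
2N\Big(1+\frac{\log(M/a)}{\log(1/\tau)}\Big).
\]
\end{lem}

\section{Algorithm design and analysis}\label{sec:algorithms}

\subsection{{\ohm} under the Euler condition}

Applying Lemma~\ref{lem:mistakes} to successive ranges of $\Delta_k$ gives the first convergence theorem.

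\begin{thm}[Superlinear convergence]\label{thm:ohm}
Suppose $f$ satisfies the Euler condition with modulus $\omega$ up to level $2\delta_0$, and $\omega(2\delta_0)\le(4N)^{-2}$. Let $K_\eps$ be the number of oracle calls after which {\ohm} has found an $\eps$-optimal point.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item If $\omega(t)\to0$ as $t\downarrow0$, then $K_\eps=o(\log(1/\eps))$.
\item If $\omega(t)=(t/\sigma)^c$ with $\sigma>0$ and $0<c\le1$, then for all $\eps\le\delta_0$,
\[
K_\eps\le4N\Lambda^2+\frac{6N}{c}\log_2\log\frac\sigma\eps .
\]
\end{enumerate}
\end{thm}

If the modulus in (ii) is valid up to level $\bar\delta$, we may take $\delta_0=\frac12\min\{1,\bar\delta,\sigma(4N)^{-2/c}\}$. Computing the anchor adds $\Ocal(n^2\Lambda)$ calls. The resulting bound is global, and $G,R,\sigma,\bar\delta$ enter only through logarithms.

\begin{thm}[Lower bound]\label{thm:lower}
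For each $c\in(0,1]$ there is a constant $C_c$ with the following property. For every deterministic method and every $K$, some $1$-Lipschitz convex function on $\R$, with minimizer in $[-1,1]$, satisfies the Euler condition with $\omega(t)=t^c$ at all levels and has $\eps_K\ge\exp(-C_ce^{cK})$.
\end{thm}

\subsection{{\zoom} for all subanalytic functions}\label{sec:zoom}

Identity \eqref{eq:euler} says that the vector field $(x,y)\mapsto(Ax-b,\,y-v)$ is tangent to the epigraph $E$ of $f$. Tangency remains meaningful on the vertical wall of Example~\ref{ex:wall}. We therefore locate boundary points of $E$, fit a tangent field to them, and follow its flow toward the minimizer. Write $\chi(x,y)=f(x)-y$, so that $E=\{\chi\le0\}$.

\paragraph{Locating boundary points.}
Bisection would cost $\log(1/\eta)$ calls for precision $\eta$, which is too much. Algorithm~\ref{alg:root} predicts the root of a convex function $\psi$ by a secant step on $\psi/\psi'$, where $\psi'$ is the subgradient returned by the oracle. The prediction is exact for any power $(s-r)^p$. The integer $m$ records how many bits of the prediction to trust.

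\begin{algorithm}[h]
\caption{\rootf}\label{alg:root}
\textbf{input:} convex $\psi$ with $\psi(0)<0\le\psi(1)$ and root $r\in(0,1]$, precision $\eta$\\
$[\alpha,\beta]=[0,1]$, \ $m=1$\\
\While{$w=\beta-\alpha>\eta$}{
$s_i=\beta+iw$ and $n_i=\psi(s_i)/\psi'(s_i)$ for $i=1,2$\\
$\hat r=s_1-wn_1/(n_2-n_1)$, or $\hat r=\beta$ if $n_1=n_2$\\
Let $[\alpha',\beta']\subseteq[\alpha,\beta]$ have length $2^{-m}w$ and midpoint closest to $\hat r$\\
\uIf{$\psi(\alpha')\le0\le\psi(\beta')$}{$[\alpha,\beta]\leftarrow[\alpha',\beta']$, \ $m\leftarrow2m$}
\uElseIf{$m>1$}{$m\leftarrow m/2$}
\Else{Replace $[\alpha,\beta]$ by a half that contains $r$}
}
\Return $\beta$
\end{algorithm}

\begin{lem}[Uniform root finding]\label{lem:root}
Let $f$ be subanalytic and $\bar R>0$. There is a constant $C$ such that, for all $z_0,z_1\in\bar R\B$ with $\chi(z_0)<0\le\chi(z_1)$ and all $\eta\in(0,1)$, {\rootf} applied to $\psi(s)=\chi(z_0+s(z_1-z_0))$ returns $\beta\in[r,r+\eta]$ after at most $C\log(2+\log(1/\eta))$ oracle calls.
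\end{lem}

\paragraph{Following the flow.}
A \emph{frame} is an affine map $(u,s)\mapsto(Qu+x,\,\lambda s+y)$ of $\R^{n+1}$ with $Q$ invertible and $\lambda>0$. A \emph{field} is an affine map $X(u,s)=(Bu-b,\,as-v)$, where $B$ is any matrix. We call $a$ its \emph{rate}. We represent both by matrices acting on $(u,s,1)$, with last row $(0,\dots,0,1)$ for frames and zero for fields. Then the flow $e^{TX}$ is a frame. For a frame $H$, the matrix $HXH^{-1}$ is a field with the same rate as $X$.

Let $\rho=\sqrt n(n+1)$, and let $\mathcal Q_j$ be a finite $\frac1j$-net of the sphere of radius $\rho+5$ in $\R^{n+1}$. The initial rounding in Algorithm~\ref{alg:zoom} is the weak L\"owner--John ellipsoid of \cite[Theorem~4.6.1]{gls}. That theorem finds, in finitely many separation queries, an ellipsoid inside a convex body whose concentric dilation by $\rho$ contains the body.

\begin{algorithm}[h]
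\caption{\zoom$(j)$}\label{alg:zoom}
Find $\bar x$ with $\delta(\bar x)\le e^{-j^2}$, and set $\bar y=f(\bar x)+e^{-j^2}$\\
Find $x_c,Q$ with $x_c+Q\B\subseteq\{f\le\bar y\}\subseteq x_c+\rho Q\B$\\
$F_1(u,s)=(x_c+Qu,\ \bar y+e^{-j^2}(1+s))$\\
\For{$k=1,2,\dots$}{
$T_k=(1+j^{-2})^{k-1}$, \ $\eta_k=e^{-jT_k}$\\
Evaluate $\chi(F_k(0))$, and stop if it is nonnegative\\
\For{$q\in\mathcal Q_j$ with $\chi(F_k(q))\ge0$}{
$z_q=\beta q$, where $\beta$ is returned by {\rootf} for $s\mapsto\chi(F_k(sq))$ with precision $\eta_k$\\
$\nu_q=$ a subgradient of $\chi\circ F_k$ at $z_q$, scaled to unit length
}
Let $X_k$ minimize $\max_q|\ip{\nu_q}{X(z_q)}|+\sqrt{\eta_k}\,\|X\|$ over fields of rate $1$\\
$F_{k+1}=F_k\,e^{-T_kX_k}$
}
\end{algorithm}

An empty maximum is read as zero. The fitted field need not approach the generator $X_0(u,s)=(Au,s)$ from Theorem~\ref{thm:shape}, because $E_0$ may have other symmetries. It is enough that it is close to some symmetry.

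Let $\Tcal$ be the linear space of fields with $\ip{\nu}{X(z)}=0$ for every $z\in\partial E_0$ and every outer normal $\nu$ at $z$. Orthogonality of fields refers to the Frobenius inner product. Call a pair $(z,\nu)$ \emph{$\zeta$-supporting} if
\[
\|\nu\|=1,\qquad\dist(z,E_0)\le\zeta,\qquad\ip{\nu}{w-z}\le\zeta\ \text{ for all }w\in E_0\cap(z+\B).
\]

\begin{lem}[Tangent fields]\label{lem:tangent}
Let $f$ be subanalytic.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item A field $X$ lies in $\Tcal$ if and only if $e^{TX}E_0=E_0$ for all $T\in\R$. In particular, $X_0\in\Tcal$.
\item If $X\in\Tcal$ and $(z,\nu)$ is $\zeta$-supporting, then $|\ip{\nu}{X(z)}|=\Ocal(\|X\|\sqrt\zeta)$ as $\zeta\to0$, uniformly over bounded $z$.
\item There is $\gamma_0>0$ with the following property. For each field $Y\perp\Tcal$ there is $z_Y\in\partial E_0$ of height less than $1$ such that $|\ip{\nu}{Y(z)}|\ge\gamma_0\|Y\|$ for every $\gamma_0$-supporting pair with $\|z-z_Y\|\le\gamma_0$.
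\end{enumerate}
\end{lem}

By (iii), a fixed number of boundary points detects every nontangent field, however high the precision. Each stage then multiplies the number of correct digits by $1+j^{-2}$.

\begin{thm}[Superlinear convergence on subanalytic functions]\label{thm:zoom}
Let $f$ be subanalytic. For every sufficiently large $j$, \zoom$(j)$ never stops, and it finds an $\eps$-optimal point in $\Ocal((\log\log(1/\eps))^2)$ oracle calls as $\eps\downarrow0$. The constant depends on $f$ and $j$.
\end{thm}

\subsection{One method for all cases}

We remove the unknown parameters by interleaving guesses. Given a modulus, \emph{restarted} {\ohm} runs in epochs $i=1,2,\dots$. Epoch $i$ computes an anchor for $\delta_0=2^{-i}$ and runs {\ohm} for $2^i$ oracle calls, or until $\Theta_k$ is empty. Define the following threads, for $j=1,2,\dots$.
\begin{itemize}[itemsep=0pt]
\item Thread $1$ is the ellipsoid method.
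\item Thread $3j-1$ is restarted {\ohm} with $\omega(t)=t^{1/j}$.
\item Thread $3j$ is restarted {\ohm} with the constant modulus $\exp(-16^j)$.
\item Thread $3j+1$ is \zoom$(j)$.
\end{itemize}
Thread $r$ receives the oracle calls whose index is an odd multiple of $2^{r-1}$. A thread that has stopped repeats its last query.

\begin{thm}[Main theorem]\label{thm:universal}
This deterministic method takes only $n,R,G$ as input. Under \textbf{A1} it has all of the following guarantees.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item It finds an $\eps$-optimal point in $\Ocal(n^2\log(GR/\eps))$ calls, for every $\eps\le\frac12$.
\item If the Euler condition holds with $\omega(t)\to0$, then $\eps_K^{1/K}\to0$.
\item If it holds with $\omega(t)=\Ocal(t^c)$, $c>0$, then $\eps_K\le\exp(-e^{\gamma K})$ for some $\gamma>0$ and all large $K$.
\item If $f$ is subanalytic, then $\eps_K\le\exp(-e^{\gamma\sqrt K})$ for some $\gamma>0$ and all large $K$.
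\end{enumerate}
\end{thm}

\section{Design choices in {\ohm}}\label{sec:practical}

\paragraph{Choice of candidate matrices.}
A smaller space $\mathcal L$ lowers the bound in Theorem~\ref{thm:ohm}, provided that it contains $A^\star$. Table~\ref{tab:patterns} lists three choices. In \osgm, the superlinear guarantee requires the candidate set to contain the inverse Hessian. Here a scalar is enough for every smooth strongly convex function with a continuous Hessian. It is also enough for the piecewise quadratic in \cite[Example~5.1]{osgm1}, which has no Hessian at its minimizer.

\begin{table}[h]
\centering
\caption{Candidate spaces and the problems they cover.}\label{tab:patterns}
\begin{tabular}{lll}
\toprule
Pattern & $N$ & Typical problems\\
\midrule
Scalar & $n+2$ & Cases (i) and (ii) of Proposition~\ref{prop:examples}\\
Diagonal & $2n+1$ & Smooth loss plus $\ell_1$ penalty, nondegenerate minimizer\\
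Full & $(n+1)(n+2)/2$ & All of Propositions~\ref{prop:examples} and~\ref{prop:balanced}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Iteration cost.}
Iteration $k$ of {\ohm} solves a semidefinite program with $N$ variables and $\Ocal(k)$ linear inequalities. This is reasonable when $n$ is moderate and the oracle is expensive. {\zoom} uses a net of exponential size and is intended only as a complexity result.

\section{Related work}\label{sec:related}

\paragraph{Online scaling and quasi-Newton methods.}
Our starting point is the idea in \cite{osgm1,osgm2} that superlinear convergence follows when an online learner competes with a benchmark whose feedback vanishes at the solution. Online learning of curvature also appears in \cite{jjm,mp}, and explicit rates for classical quasi-Newton methods in \cite{rn}. These superlinear guarantees require a nonsingular Hessian. The extension of {\osgm} to operator splitting \cite{split} treats nonsmooth terms through smooth envelopes, which requires proximal maps. BFGS often converges linearly on nonsmooth problems in experiments \cite{lo}.

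\paragraph{Fast local methods for nonsmooth functions.}
Lemar\'echal and Mifflin \cite{lm} obtained superlinear convergence in one dimension. In several variables, the $\mathcal{VU}$-algorithm \cite{ms05} is superlinear along its serious steps under suitable conditions, but that rate does not count the oracle calls between those steps. The subspace $V$ in Proposition~\ref{prop:examples} comes from $\mathcal{VU}$ theory \cite{los} and partial smoothness \cite{lewis}. The closest result to Theorem~\ref{thm:ohm} is the SuperPolyak method of Charisopoulos and Davis \cite{cd}. It is doubly exponential on sharp semismooth problems with known optimal value, which corresponds to $A^\star=I$ with $v$ known. Table~\ref{tab:related} compares the guarantees. Several of these methods also apply to nonconvex functions, and most have much cheaper iterations than ours.

\begin{table}[h]
\centering
\caption{Local rates for nonsmooth minimization.}\label{tab:related}
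\small
\begin{tabular}{llll}
\toprule
Method & Problem class & Also uses & Rate\\
\midrule
NTDescent \cite{dj} & Quadratic growth, active manifold & & Nearly linear\\
Survey descent \cite{hl} & Nondegenerate maxima & A good initial survey & Linear\\
$\mathcal{VU}$-algorithm \cite{ms05} & $\mathcal{VU}$ structure & $\mathcal U$-Hessian estimates & Superlinear in serious steps\\
Bundle Newton \cite{lw} & Nondegenerate maxima & Hessians, a good bundle & Multistep quadratic\\
SuperPolyak \cite{cd} & Sharp, semismooth & $f^\star$ & $\Ocal(\log\log\frac1\eps)$ calls\\
Theorem~\ref{thm:universal}(iii) & Nondegenerate maxima & & $\Ocal(\log\log\frac1\eps)$ calls\\
Theorem~\ref{thm:universal}(iv) & All subanalytic convex & & $\Ocal((\log\log\frac1\eps)^2)$ calls\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Homogeneous models and optimistic learning.}
Jacobson and Oksman \cite{jo} fitted Euler's identity with a scalar degree, and obtained finite termination on differentiable homogeneous functions. The matrix exponent is what lets us treat kinks and flat directions together. Choosing the consistent model with the lowest value is the principle behind Kelley's method \cite{kelley} and optimistic bandit algorithms. Lemma~\ref{lem:mistakes} is a bound of eluder-dimension type \cite{rvr}, proved by the determinant exchange used for barycentric spanners \cite{ak}. Passing to $\psi/\psi'$ at a root of unknown multiplicity goes back to Schr\"oder \cite{schroeder}.

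\paragraph{Relation to classical lower bounds.}
Convex minimization needs $\Omega(n\log(1/\eps))$ calls in the worst case \cite{ny}, and the hard functions are polyhedral. The hard function changes with $\eps$, however. So the constants in Theorem~\ref{thm:universal}(iv) must depend on $f$. The theorem shows that no fixed subanalytic function remains hard as $\eps\to0$.

\section{Conclusions}

A convex function need not have a Hessian at its minimizer, but a subanalytic one always has a matrix that describes how its level sets shrink. Learning this scaling from subgradients gives superlinear convergence on the whole class. Three questions remain: whether $\Ocal(\log\log(1/\eps))$ calls always suffice, whether the factor $n^2$ in {\ohm} can be lowered to $n$, and whether a low-rank update can replace its semidefinite program.

\newpage
\appendix

\section{Auxiliary results}

``Definable'' means definable in $\R_{\rm an}$. We use three standard facts about this structure and one elementary fact about convex sets.

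\begin{enumerate}[label=\textbf{F\arabic*},leftmargin=28pt]
\item\label{f:def} Sets and functions given by first-order formulas in definable data are definable. Every definable family of nonempty sets has a definable selection \cite{vdm}.

\item\label{f:puiseux} For small $t>0$, a definable function of $t$ is a convergent Laurent series in $t^{1/l}$, for some integer $l\ge1$, with finitely many negative powers \cite{vdm}.

\item\label{f:prep} (Preparation theorem \cite{par,lr}.) Let $\phi_a:(0,1)\to\R$ be a definable family of functions. There are an integer $m_0$ and a finite list of tuples $(p,l,\mathcal K,U)$, with $p$ rational, $l$ a positive integer, $\mathcal K$ compact, and $U$ analytic and nonvanishing near $\mathcal K$, such that the following holds. For each $a$, at most $m_0$ cut points divide $(0,1)$ into open intervals. On each interval, for one tuple in the list,
\[
\phi_a(u)=\kappa\,|u-\xi|^p\;U\big(\kappa_0,\ \kappa_1|u-\xi|^{1/l},\ \kappa_2|u-\xi|^{-1/l}\big).
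\]
The numbers $\kappa,\kappa_1,\kappa_2,\xi$ and the vector $\kappa_0$ depend only on $a$ and the interval. The point $\xi$ is outside the interval, and the argument of $U$ stays in $\mathcal K$.

\item\label{f:ball} If a closed convex set $W$ comes within $\zeta$ of every point of $z+r\B$, where $r>\zeta$, then $W\supseteq z+(r-\zeta)\B$. Indeed, if a point of the smaller ball were outside $W$, moving it by $\zeta$ directly away from its projection would give a point of $z+r\B$ at distance more than $\zeta$ from $W$.
\end{enumerate}

\section{Proof of results in Section \ref{sec:feedback}}

\subsection{Proof of Lemma \ref{lem:blowup}}

Finite convex functions that converge pointwise converge uniformly on bounded sets and are eventually equi-Lipschitz there \cite[Theorems~10.6 and~10.8]{rock}. The limit $f_0$ is convex and vanishes only at $0$, so $f_0>2$ on the sphere of some radius $r$. For small $t$, convexity then gives $\{f_t\le1\}\subseteq r\B$. Since $f_t(\lambda^Au)=\lambda f_{\lambda t}(u)$, we also have $f_0(\lambda^Au)=\lambda f_0(u)$. Let $\zeta(t)=\sup_{3r\B}|f_t-f_0|$.

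Take $x$ with $t=\delta(x)>0$ small, and $g\in\partial f(x)$. Put $u=t^{-A}(x-x^\star)$ and $\bar g=t^Ag/t$. Then $f_t(u)=1$ and $\bar g\in\partial f_t(u)$, so $u$ and $\bar g$ are bounded. For $|s|\le1$,
\[
\ip{\bar g}{e^{sA}u-u}\le f_t(e^{sA}u)-1\le e^sf_0(u)+\zeta(t)-1\le e^s-1+4\zeta(t).
\]
Expanding in $s$ gives
\[
s\,(\ip{\bar g}{Au}-1)\le4\zeta(t)+Cs^2 .
\]
Choose $s=\pm\sqrt{\zeta(t)}$, or let $s\to0^\pm$ if $\zeta(t)=0$. Since $\ip{\bar g}{Au}=\ip{g}{A(x-x^\star)}/t$, the Euler condition holds with any positive nondecreasing $\omega(t)\ge(4+C)\sup_{t'\le t}\sqrt{\zeta(t')}$. \qed

\subsection{Proof of Proposition \ref{prop:examples}}

\paragraph{Cases (i) and (ii).}
In (i), $f_t$ with $A=I$ converges to the directional derivative $f'(x^\star;\cdot)$, which is positive away from $0$. In (ii), the hypothesis is that of Lemma~\ref{lem:blowup} with $A=\frac12I$.

\paragraph{Case (iii).}
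Since $0\in\partial f(x^\star)$, the normal space of $\mathcal M$ is $V$. Locally $\mathcal M=\{x^\star+u+w(u):u\in V^\perp\}$, where $w(u)\in V$ and
\[
w(u)=w_2(u)+o(\|u\|^2),\qquad\delta(x^\star+u+w(u))=Q(u)+o(\|u\|^2)
\]
for a quadratic map $w_2$ and a positive definite quadratic form $Q$.

Fix $u\in V^\perp$ and $y\in V$. Put $d=y-w_2(u)$ and $m_t=x^\star+\sqrt t\,u+w(\sqrt t\,u)\in\mathcal M$. For $A=\frac12(I+\Pi_V)$ we have $x^\star+t^A(u+y)=m_t+td+o(t)$. By convexity,
\[
\max_{g\in\partial f(m_t)}\ip gd\le\frac{f(m_t+td)-f(m_t)}t\le\max_{g\in\partial f(m_t+td)}\ip gd .
\]
The left side tends to $f'(x^\star;d)$ by continuity of $\partial f$ along $\mathcal M$. The right side has limit superior at most $f'(x^\star;d)$ by outer semicontinuity of $\partial f$. As $f$ is locally Lipschitz,
\[
f_t(u+y)\to Q(u)+f'(x^\star;\,y-w_2(u)).
\]
Because $0\in\operatorname{ri}\partial f(x^\star)$, the derivative $f'(x^\star;\cdot)$ is positive on $V\setminus\{0\}$. So the limit is positive away from $0$, and Lemma~\ref{lem:blowup} applies.

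\paragraph{Case (iv).}
Write $f=\max_i\varphi_i$, $h=x-x^\star$ and $\delta=\delta(x)$. Nondegeneracy gives $\|h\|=\Ocal(\sqrt\delta)$ and $\|\Pi_Vh\|=\Ocal(f'(x^\star;h))=\Ocal(\delta)$. For small $\delta$, any piece $\varphi_i$ active at $x$ is active at $x^\star$. Hence $\nabla\varphi_i(x^\star)\in V$, and the trapezoid rule gives
\begin{align*}
\delta&=\tfrac12\ip{\nabla\varphi_i(x)}{h}+\tfrac12\ip{\nabla\varphi_i(x^\star)}{\Pi_Vh}+\Ocal(\|h\|^3)\\
&=\ip{\nabla\varphi_i(x)}{\tfrac12(I+\Pi_V)h}+\Ocal(\|h\|\,\|\Pi_Vh\|+\|h\|^3).
\end{align*}
The error is $\Ocal(\delta^{3/2})$. Every subgradient is a convex combination of active gradients, so it satisfies the same estimate. \qed

\subsection{Proof of Theorem \ref{thm:shape}}

For $0<t\le1$, let $\|\cdot\|_t$ be the norm with unit ball $S_t-S_t$. By \textbf{A1}, $S_t$ contains $\frac tG\B$ and has diameter at most $R$. Therefore
\begin{equation}\label{eq:norms}
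\|h\|/R\le\|h\|_t\le G\|h\|/t .
\end{equation}

\paragraph{The matrix $A$.}
For $h\ne0$, the function $t\mapsto\|h\|_t$ is definable. By \ref{f:puiseux} and \eqref{eq:norms}, it has exact order $t^{-a(h)}$ for a rational $a(h)\in[0,1]$. By the triangle inequality, the sets
\[
V_p=\{0\}\cup\{h\ne0:a(h)\le p\}
\]
form an increasing chain of subspaces. Choose an orthonormal basis $e_1,\dots,e_n$ adapted to this chain, and set $Ae_i=a(e_i)e_i$. Then $V_p$ is spanned by the $e_i$ with $a(e_i)\le p$. Also $\|t^Au\|_t\le C\|u\|$ for small $t$, so
\begin{equation}\label{eq:fat}
t^{-A}(S_t-S_t)\supseteq\B/C .
\end{equation}

\paragraph{The rescaled sets are bounded.}
By \ref{f:def}, there is a definable curve $h(t)\in S_t$ that maximizes $\|t^{-A}h\|$ over $S_t$. The curve is bounded, so by \ref{f:puiseux},
\[
h(t)=\textstyle\sum_{i=1}^mt^{p_i}h_i+\Ocal(t)
\]
with distinct exponents $p_i\in[0,1)$. The level sets are nested and contain $0$, so $\|h(2^{-l}t)\|_t\le1$ for $l=0,\dots,m-1$. By \eqref{eq:norms}, an $\Ocal(t)$ remainder is bounded in $\|\cdot\|_t$. Hence
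\[
\big\|\textstyle\sum_{i=1}^m2^{-lp_i}\,t^{p_i}h_i\big\|_t=\Ocal(1),\qquad l=0,\dots,m-1 .
\]
The Vandermonde matrix $(2^{-lp_i})_{l,i}$ is invertible, so $\|t^{p_i}h_i\|_t=\Ocal(1)$ for each $i$. This means that $h_i\in V_{p_i}$, so $t^{p_i}t^{-A}h_i$ is bounded. The rescaled remainder is bounded because $A\preceq I$. Thus $t^{-A}S_t$ stays bounded as $t\downarrow0$.

\paragraph{Convergence.}
The support functions of $t^{-A}S_t$ form a definable family, and they are equi-Lipschitz for small $t$. By \ref{f:puiseux} they converge pointwise, hence uniformly on the unit sphere. Their limit is the support function of a definable compact convex set $S\ni0$. By \eqref{eq:fat}, $S-S$ contains a ball, so $S$ has nonempty interior. Finally, $d_H(t^{-A}S_t,S)$ is definable and tends to zero, so it is $\Ocal(t^c)$ by \ref{f:puiseux}. \qed

\subsection{Proof of Proposition \ref{prop:balanced}}

Take $A$ and $S$ from Theorem~\ref{thm:shape}. The sets $S_t$ shrink to $\{0\}$, so \eqref{eq:fat} forces $A\succ0$. We may assume $C\ge1$. Convexity gives $\delta(x^\star-h/C)\le\delta(x^\star+h)$ for small $h$. Hence $-S/C\subseteq S$, and so $0\in\operatorname{int}S$.

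Let $f_0$ be the function with epigraph $E_0$. Its level sets $s^AS$ shrink to $\{0\}$ as $s\downarrow0$ and exhaust $\R^n$ as $s\to\infty$. So $f_0$ is finite, and positive away from $0$.

Given $r$, choose $\lambda$ with $\lambda^AS\supseteq(r+3)\B$. By \eqref{eq:sections} and \ref{f:ball}, both $f_0$ and $f_t$ take values in $[0,\lambda]$ on $(r+2)\B$ for small $t$. They are therefore $\lambda$-Lipschitz on $(r+1)\B$. Now \eqref{eq:sections} gives $|f_t-f_0|=\Ocal(t^c)$ on $r\B$, and Lemma~\ref{lem:blowup} applies.

If $f$ is a polynomial of degree $d$, then $\varphi(s)=\delta(x^\star+sh)$ has degree at most $d$, and it is nonnegative and nondecreasing on $[0,1]$. Equivalence of norms on such polynomials gives $\varphi(-1)\le C_d\max_{[0,1]}|\varphi|=C_d\varphi(1)$. \qed

\section{Proof of results in Section \ref{sec:learning}}

By \textbf{A1} and $\delta_0\le\frac12$, the set $\{f\le f(\bar x)+\delta_0\}$ lies in the interior of $\bar x+R\B$, and subgradients on this ball have norm at most $G$. In particular $GR\ge\delta_0$, so $\Lambda\ge\log5$.

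\subsection{Proof of Lemma \ref{lem:progress}}

\paragraph{Backtracking.}
As $\lambda$ decreases from $\infty$ to $0$, the curve $h(\lambda)=(A_k+\lambda I)^{-1}b_k$ runs from $0$ to $A_k^\dagger b_k$. Cut it off if its norm reaches $R$. In either case $f(\bar x+h)>f(\bar x)+\delta_0$ at the far end. Each coordinate in an eigenbasis of $A_k$ is monotone, so the curve has length at most $\sqrt nR$.

Bisect by arclength. Keep an arc on which $f-f(\bar x)$ is below $\delta_0/2$ at one end and above $\delta_0$ at the other, and stop when the midpoint value lies in $[\delta_0/2,\delta_0]$. Such an arc is longer than $\delta_0/(2G)$. So at most $\log_2(4\sqrt nGR/\delta_0)\le\Lambda/\log2$ midpoints are tested.

\paragraph{Feedback.}
Without backtracking, $A_k(x^k-\bar x)=b_k$ and $\ell_{x^k}(\theta_k)=\Delta_k$. With backtracking, $A_k(x^k-\bar x)-b_k=-\lambda(x^k-\bar x)$. For the subgradient $g^k$ returned at $x^k$, convexity then gives
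\[
\ell_{x^k}(\theta_k)=\Delta_k+\lambda\ip{g^k}{x^k-\bar x}\ge\Delta_k+\lambda\,[f(x^k)-f(\bar x)]\ge\Delta_k .
\]

\paragraph{The true model survives.}
Put $h=x^\star-\bar x$. The Cauchy--Schwarz inequality gives
\[
(A^\star h)(A^\star h)^\top\preceq\ip h{A^\star h}A^\star\preceq R^2A^\star,
\]
so $\theta^\star\in\Theta_1$. If $\theta^\star\in\Theta_k$, then $f(\bar x)-\delta_0\le v_k\le f^\star$, and hence $\delta(x^k)\le\Delta_k\le2\delta_0$. The Euler condition gives
\[
|\ell_{x^k}(\theta^\star)|\le\omega(\delta(x^k))\,\delta(x^k)\le\omega(\Delta_k)\Delta_k .
\]
So $\theta^\star\in\Theta_{k+1}$. \qed

\subsection{Proof of Lemma \ref{lem:mistakes}}

Identify a model with the vector $(A,\,b/R,\,v/(GR))\in\R^N$, using the Frobenius norm on $\mathcal L$. Then $\ell_{x^k}$ is affine with a gradient $\phi_k$ of norm at most $\sqrt3GR$. The vector $d_k=\theta_k-\theta^\star$ has norm at most $D=\sqrt{n+5}$. Hence $D\|\phi_k\|\le M$.

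Consider only the iterations with $a\le\Delta_k\le a'$, and put $u_k=\phi_k/(2\tau\Delta_k)$. For two such iterations $i<k$, both $\theta_k$ and $\theta^\star$ satisfy the constraint added at iteration $i$. Together with Lemma~\ref{lem:progress}, this gives
\[
|\ip{u_i}{d_k}|\le1,\qquad\ip{u_k}{d_k}\ge\frac{1-\tau}{2\tau}\ge\frac1{4\tau}.
\]

We maintain a basis $w_1,\dots,w_N$ of $\R^N$. Initially it is an orthonormal basis divided by $D$. Just before iteration $k$, each $w_l$ is an initial vector or an earlier $u_i$, so $|\ip{w_l}{d_k}|\le1$. Write $u_k=\sum_l\alpha_lw_l$. Then $\sum_l|\alpha_l|\ge1/(4\tau)$, so some $l$ has
\[
|\alpha_l|\ge\frac1{4N\tau}\ge\tau^{-1/2}.
\]
Replace this $w_l$ by $u_k$. The absolute determinant of the basis grows by a factor of at least $\tau^{-1/2}$.

The determinant starts at $D^{-N}$, and every basis vector has norm at most $M/(D\tau a)$. After $m$ replacements, Hadamard's inequality gives $\tau^{-m/2}\le(M/(\tau a))^N$. Taking logarithms proves the claim. \qed

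\section{Proof of results in Section \ref{sec:algorithms}}

\subsection{Proof of Theorem \ref{thm:ohm}}

Since $N\ge3$, we have $\log(1/\omega(2\delta_0))\ge4$. An iteration that backtracks has $\Delta_k\ge\delta_0/2$. By Lemma~\ref{lem:mistakes} and $\Lambda\ge\log5$, the number of such iterations is at most $2N(1+\frac14(\Lambda+\log2))\le2N\Lambda$. Backtracking therefore costs at most $3N\Lambda^2$ calls in total. Counting the call at the anchor and the first iteration with $\Delta_k\le\eps$, we get
\begin{equation}\label{eq:count}
K_\eps\le2+3N\Lambda^2+\#\{k:\Delta_k>\eps\}.
\end{equation}

\paragraph{Part (i).}
Fix $a'\le2\delta_0$, and apply Lemma~\ref{lem:mistakes} to the ranges $[a',2\delta_0]$ and $[\eps,a']$. The first count does not depend on $\eps$, so
\[
\limsup_{\eps\downarrow0}\frac{K_\eps}{\log(1/\eps)}\le\frac{2N}{\log(1/\omega(a'))}.
\]
Let $a'\downarrow0$.

\paragraph{Part (ii).}
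Put $s_i=2^i\log(\sigma/(2\delta_0))$ for $i\ge0$. Then $cs_i\ge4\cdot2^i$ and $\sigma>\delta_0$. The range $[\sigma e^{-2s_i},\sigma e^{-s_i}]$ has $\tau=e^{-cs_i}$. By Lemma~\ref{lem:mistakes}, it contains at most
\[
2N\Big(1+\frac{\Lambda+2s_i}{cs_i}\Big)\le\frac{6N}c+\frac{N\Lambda}{2^{i+1}}
\]
of the values $\Delta_k$. Since $s_0\ge4$, at most $\log_2\log(\sigma/\eps)-1$ such ranges cover $(\eps,2\delta_0]$. Sum over them and substitute in \eqref{eq:count}, using $2\le6N/c$ and $\Lambda\le\Lambda^2$. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

\paragraph{Construction.}
Let $r_{i+1}=r_i^{1+c}/200$, with $r_1$ so small that $\sum_ir_i^c\le1$. Given bits $\beta_1,\dots,\beta_K$, define affine functions $\lambda_i$ and points $\xi_i$ by $\lambda_0(x)=x$, $\xi_0=0$ and
\[
\lambda_i(x)=\lambda_{i-1}(x)+\tfrac1{32}\beta_ir_i^c\,(\xi_{i-1}+r_i-x),\qquad\lambda_i(\xi_i)=-\xi_i .
\]
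All slopes lie in $[\frac{31}{32},1]$, so $\xi_{i-1}-\xi_i\in\beta_ir_i^{1+c}\cdot[\frac1{64},\frac1{63}]$. Put $I_i=[\xi_{i-1}-r_i,\,\xi_{i-1}+r_i]$. The two values of $\beta_i$ give disjoint intervals $I_{i+1}$, and both lie in the middle half of $I_i$.

Let $f(x)=\max\{-x,\lambda_0(x),\dots,\lambda_K(x)\}$. The values $\lambda_i(\xi_K)$ are nondecreasing in $i$, so $x^\star=\xi_K$ and $f^\star=\lambda_K(\xi_K)$.

\paragraph{The adversary.}
Let $l>i$. To the right of $I_{i+1}$ we have $\lambda_l\le\lambda_i$, and to its left we have $\lambda_l(x)<-x$. So outside $I_{i+1}$, the function $f$ depends only on $\beta_1,\dots,\beta_i$. Choose $\beta_i$ so that query $i$ is outside $I_{i+1}$. Then all $K$ queries miss $I_{K+1}$, and $\eps_K\ge r_{K+1}/2$. The recursion gives $\log(2/r_{K+1})\le C_c(1+c)^K\le C_ce^{cK}$.

\paragraph{The Euler condition.}
Take $A^\star=1$. The identity is exact for $x<x^\star$. Let $x>x^\star$, and let $\lambda_i$ be active at $x$. For its slope, the error in the identity is $\lambda_K(x^\star)-\lambda_i(x^\star)\ge0$. This is zero unless $\beta_l=1$ for some $l>i$. If $l$ is the first such index, the error is at most
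\[
\tfrac3{64}\textstyle\sum_{l'\ge l}r_{l'}^{1+c}\le r_l^{1+c}/16 .
\]
Since $\lambda_{l-1}=\lambda_i$ is active, $x\ge\xi_{l-1}+r_l$, and so $\delta(x)\ge r_l/4$. The error is therefore at most $\delta(x)^{1+c}$. Convex combinations of active slopes satisfy the same bound. \qed

\subsection{Proof of Lemma \ref{lem:root}}

Put $\phi(u)=\psi(r+u)$. It is convex and positive for $u>0$, with $\phi(0)=0$. It has the form $f(x+uh)-f(x)-uy$, with $(x,h,y)$ in a fixed ball. So its restriction to $(0,1)$ belongs to one definable family, to which we apply \ref{f:prep}. All constants below depend only on this family.

Call a number a \emph{critical scale} if it is $1$, a cut point, or a nonzero $|\xi|$ for one of the intervals. There are at most $m_1=2m_0+2$ of them. When the bracket has width $w=2^{-J}$, let $d=d(J)$ be the distance from $J$ to the set $\{-\log_2\lambda:\lambda\text{ critical}\}$. The function $d$ is $1$-Lipschitz, and $d(J)\le J$.

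\paragraph{Away from critical scales, $\phi$ is nearly a power.}
Let $d$ be large. The window $(2^{-d}w,2^dw)$ lies in one interval of \ref{f:prep}. We claim that, with $\zeta=2^{-d/l}$ and $p'\in\{p,0\}$,
\begin{equation}\label{eq:power}
\phi(\lambda w)/\phi(w)=\lambda^{p'}+\Ocal(\zeta)\qquad\text{for }\lambda\in[\tfrac12,4].
\end{equation}
The function $U$ is Lipschitz and bounded away from zero on $\mathcal K$. It remains to control $|u-\xi|$ and the arguments of $U$ for $u\in[w/2,4w]$. There are two cases.
\begin{itemize}[leftmargin=12pt]
\item If $|\xi|\le2^{-d}w$, then $|u-\xi|=u(1+\Ocal(2^{-d}))$. The arguments of $U$ are bounded at the points $2^{d-1}w$ and $2^{1-d}w$. This gives $|\kappa_1|w^{1/l}=\Ocal(\zeta)$ and $|\kappa_2|w^{-1/l}=\Ocal(\zeta)$. So \eqref{eq:power} holds with $p'=p$.
\item If $|\xi|\ge2^dw$, then $|u-\xi|=|\xi|(1+\Ocal(2^{-d}))$. The bounded arguments of $U$ vary by $\Ocal(2^{-d})$. So \eqref{eq:power} holds with $p'=0$.
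\end{itemize}
Convexity gives $\phi(2w)\ge2\phi(w)$. There are finitely many possible exponents, so $p'\ge1$ once $d$ is large.

\paragraph{The prediction is accurate.}
Any subgradient of $\phi$ lies between the backward and forward difference quotients with step $\sqrt\zeta\,w$. By \eqref{eq:power},
\[
w\,\phi'(\lambda w)/\phi(w)=p'\lambda^{p'-1}+\Ocal(\sqrt\zeta)\qquad\text{for }\lambda\in[1,3].
\]
Since $s_i-r\in[w,3w]$, we obtain $n_i=(s_i-r)/p'+\Ocal(\sqrt\zeta\,w)$. Hence $|\hat r-r|=\Ocal(\sqrt\zeta\,w)$. The test in Algorithm~\ref{alg:root} succeeds if $|\hat r-r|\le2^{-m-1}w$. So there is $C_0\ge1$ such that the test succeeds whenever $d\ge C_0m$.

\paragraph{Counting rounds.}
The inequality $d\le2C_0m$ holds initially, and every round preserves it.
\begin{itemize}[leftmargin=12pt,itemsep=0pt]
\item A success increases $d$ by at most $m$ and doubles $m$.
\item A failure with $m>1$ has $d<C_0m$. It keeps $d$ and halves $m$.
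\item A failure with $m=1$ has $d<C_0$ and increases $d$ by at most $1$.
\end{itemize}
Rounds of the first and third kinds increase $J$ by $m\ge(1+d)/(1+2C_0)$. For each $i\ge0$, the values of $J$ with $2^i\le1+d(J)<2^{i+1}$ are covered by $m_1$ intervals of length $2^{i+2}$. So only $\Ocal(1)$ rounds of these two kinds start at such values. Since $d\le J<\log_2(1/\eta)$, there are $\Ocal(\log(2+\log(1/\eta)))$ of them in total. Rounds of the second kind are no more numerous than successes. Each round uses at most five oracle calls. \qed

\subsection{Proof of Lemma \ref{lem:tangent}}

\paragraph{Part (i).}
Let $X\in\Tcal$, let $\dot z=X(z)$, and let $\bar z=\Pi_{E_0}z$. The vector $z-\bar z$ is zero or an outer normal at $\bar z$. Hence
\[
\tfrac{d}{dT}\tfrac12\dist(z,E_0)^2=\ip{z-\bar z}{X(z)-X(\bar z)}\le\|X\|\dist(z,E_0)^2 .
\]
By Gr\"onwall's inequality, the forward flow preserves $E_0$. The same holds for $-X$. Conversely, suppose the flow preserves $E_0$, and let $\nu$ be an outer normal at $z$. Then $T\mapsto\ip{\nu}{e^{TX}z}$ is maximal at $T=0$, so $\ip{\nu}{X(z)}=0$.

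\paragraph{Part (ii).}
Assume $\|X\|=1$, and let $\bar z=\Pi_{E_0}z$. For small $\zeta$, the points $w_\pm=e^{\pm\sqrt\zeta X}\bar z$ lie in $E_0\cap(z+\B)$. Therefore
\[
\zeta\ge\ip{\nu}{w_\pm-z}=\pm\sqrt\zeta\,\ip{\nu}{X(z)}+\Ocal(\zeta).
\]

\paragraph{Part (iii).}
Let $\Tcal_\lambda$ be the space of fields that are tangent at all boundary points of height less than $\lambda$. These spaces decrease with $\lambda>0$, and their intersection is $\Tcal$. Conjugation by $e^{TX_0}$ maps $\Tcal_\lambda$ onto $\Tcal_{e^T\lambda}$. So they all have the same dimension, and $\Tcal_1=\Tcal$.

Let $Y\perp\Tcal$ have norm $1$. Then $Y$ fails to be tangent at some boundary point of height less than $1$. Let $\pi$ be the gauge of $E_0$ about an interior point. The normal cone at a boundary point is generated by $\partial\pi$. This subdifferential is the convex hull of limits of gradients of $\pi$ at nearby points \cite[Corollary~23.7.1 and Theorem~25.6]{rock}. By homogeneity, those points may be taken on $\partial E_0$. So there is $z_Y\in\partial E_0$, of height less than $1$, that has a \emph{unique} unit outer normal $\nu_Y$ and satisfies $\ip{\nu_Y}{Y(z_Y)}\ne0$.

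Suppose $(z_i,\nu_i)$ is $\zeta_i$-supporting, with $\zeta_i\to0$ and $z_i\to z_Y$. Every limit point of $\nu_i$ is a unit outer normal at $z_Y$, so $\nu_i\to\nu_Y$. Thus the claim holds for this $Y$ with some constant $\gamma_Y>0$. It then holds for all nearby fields with the same point $z_Y$ and the constant $\gamma_Y/2$. Compactness of the unit sphere of $\Tcal^\perp$ gives a common $\gamma_0$. \qed

\subsection{Proof of Theorem \ref{thm:zoom}}

Until the last paragraph, constants depend on $f$ but not on $j$ or $k$, and $j$ is large. Take $A,S,c$ from Theorem~\ref{thm:shape}. Define the frames $D_t(u,s)=(x^\star+t^Au,\,f^\star+ts)$. They satisfy $D_t^{-1}E=E_t$ and $D_{te^{-T}}=D_te^{-TX_0}$.

Let $t_1=\bar y-f^\star$ and $t_{k+1}=t_ke^{-T_k}$. Since $\sum_{i<k}T_i=j^2(T_k-1)$,
\begin{equation}\label{eq:levels}
e^{-j^2T_k}\le t_k\le2e^{-j^2T_k},\qquad\text{and so}\qquad t_k^c=\Ocal(\eta_k)\ \text{ for }j\ge1/c .
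\end{equation}
We compare the computed frame with the ideal one through $H_k=D_{t_k}^{-1}F_k$. With $Y_k=H_kX_kH_k^{-1}$, the update becomes
\begin{equation}\label{eq:recursion}
H_{k+1}=e^{T_kX_0}\,e^{-T_kY_k}\,H_k .
\end{equation}
Let $\mathcal G$ be the group of frames that map $E_0$ onto itself and preserve height. Its elements act on $u$ as affine symmetries of the convex body $S$, so $\mathcal G$ is bounded. Let $Z=E_0\cap\{s\le1\}$.

\paragraph{The initial frame.}
The $u$-part of $H_1$ maps $\B$ into $t_1^{-A}S_{t_1}$, and its image of $\rho\B$ covers this set. The set converges to $S$ as $j\to\infty$. The $s$-part of $H_1$ is $s\mapsto1+(1+s)e^{-j^2}/t_1$, with slope in $[\frac12,1]$. Hence $H_1$ and $H_1^{-1}$ are bounded.

By construction, $H_1^{-1}E_{t_1}=F_1^{-1}E$ contains $\B$. The set $H_1^{-1}(E_{t_1}\cap\{s\le1\})$ lies in $\rho\B\times[-3,-1]$. By \eqref{eq:sections} and \ref{f:ball},
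\begin{equation}\label{eq:initial}
\tfrac34\B\subseteq H_1^{-1}E_0,\qquad H_1^{-1}Z\subseteq(\rho+\tfrac72)\B .
\end{equation}

\paragraph{The invariant.}
We prove by induction that
\begin{equation}\label{eq:invariant}
H_k=\Gamma_kB_kH_1,\qquad\Gamma_k\in\mathcal G,\qquad\|B_k-I\|\le\textstyle\prod_{i<k}(1+e^{-jT_i/4})-1 .
\end{equation}
This is trivial for $k=1$. Since $T_i\ge1+(i-1)j^{-2}$, we have $\sum_ie^{-jT_i/4}\le8je^{-j/4}$. So the last bound in \eqref{eq:invariant} tends to zero as $j\to\infty$, uniformly in $k$.

Assume \eqref{eq:invariant} at stage $k$. Then $H_k$ and $H_k^{-1}$ are bounded. Since $\Gamma_k$ preserves $E_0$ and $Z$, \eqref{eq:initial} gives
\[
\tfrac12\B\subseteq W:=H_k^{-1}E_0,\qquad H_k^{-1}Z\subseteq(\rho+4)\B .
\]
The gauge $\pi$ of $W$ is therefore $2$-Lipschitz. By \eqref{eq:sections} and \eqref{eq:levels}, the sets $W$ and $F_k^{-1}E=H_k^{-1}E_{t_k}$ are $\Ocal(\eta_k)$-close in bounded regions. Using \ref{f:ball}, we obtain for $\|z\|\le\rho+5$ that
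\begin{equation}\label{eq:gauge}
\pi(z)\le1-C\eta_k\ \Longrightarrow\ \chi(F_k(z))<0,\qquad
\pi(z)\ge1+C\eta_k\ \Longrightarrow\ \chi(F_k(z))>0 .
\end{equation}
In particular, the algorithm does not stop at stage $k$.

\paragraph{The samples are nearly supporting.}
We have $\chi(F_k(z_q))\ge0$. So the subgradient inequality gives $\ip{\nu_q}{w-z_q}\le0$ for all $w\in F_k^{-1}E$. Also $z_q$ is within $\Ocal(\eta_k)$ of this set. Let $L$ be the linear part of $H_k$, and put
\[
z_q'=H_k(z_q),\qquad\nu_q'=L^{-\top}\nu_q/\|L^{-\top}\nu_q\| .
\]
These pairs are bounded and $\Ocal(\eta_k)$-supporting. For any field $X$ and $Y=H_kXH_k^{-1}$, the residuals $\ip{\nu_q'}{Y(z_q')}$ and $\ip{\nu_q}{X(z_q)}$ agree up to a positive factor that is bounded above and below.

\paragraph{The samples are dense.}
Let $z\in\partial E_0$ have height less than $1$, and let $w=H_k^{-1}(z)$. Then $\pi(w)=1$ and $\frac12\le\|w\|\le\rho+4$. Choose $q\in\mathcal Q_j$ within $1/j$ of $(\rho+5)w/\|w\|$. Then $\pi(q)\ge\frac{\rho+5}{\rho+4}-\frac2j$, so the algorithm uses $q$ by \eqref{eq:gauge}. Again by \eqref{eq:gauge},
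\[
z_q=q/\pi(q)+\Ocal(\eta_k)=w+\Ocal(1/j).
\]
Thus $\|z_q'-z\|\le\gamma_0$. Lemma~\ref{lem:tangent}(iii) now gives
\begin{equation}\label{eq:detect}
\gamma_0\|Y\|\le\max_q|\ip{\nu_q'}{Y(z_q')}|\qquad\text{for all }Y\perp\Tcal .
\end{equation}

\paragraph{The fitted field is nearly a symmetry.}
The field $H_k^{-1}X_0H_k$ has rate $1$. By Lemma~\ref{lem:tangent}(ii), its objective value in the fitting problem is $\Ocal(\sqrt{\eta_k})$. Hence $\|Y_k\|=\Ocal(1)$, and all residuals of $Y_k$ are $\Ocal(\sqrt{\eta_k})$.

Split $Y_k$ into its components in $\Tcal$ and $\Tcal^\perp$. By Lemma~\ref{lem:tangent}(ii), the first component has residuals $\Ocal(\sqrt{\eta_k})$, and therefore so does the second. By \eqref{eq:detect}, the second has norm $\Ocal(\sqrt{\eta_k})$. The first then has rate $1+\Ocal(\sqrt{\eta_k})$. Dividing it by its rate gives $\bar Y\in\Tcal$ of rate $1$ with
\[
\|Y_k-\bar Y\|=\Ocal(\sqrt{\eta_k}).
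\]
The vector $(0,-1)$ is an outer normal of $E_0$ at the origin. Tangency there shows that the last component of $\bar Y(u,s)$ is $s$. By Lemma~\ref{lem:tangent}(i), $\Gamma=e^{T_kX_0}e^{-T_k\bar Y}$ belongs to $\mathcal G$.

\paragraph{Closing the induction.}
The bound $\|e^P-e^{P'}\|\le\|P-P'\|\,e^{\max\{\|P\|,\|P'\|\}}$ gives
\[
e^{T_kX_0}e^{-T_kY_k}=\Gamma(I+P_k),\qquad\|P_k\|\le Ce^{CT_k}\sqrt{\eta_k}=Ce^{(C-j/2)T_k}.
\]
By \eqref{eq:recursion},
\[
H_{k+1}=(\Gamma\Gamma_k)\,(I+\Gamma_k^{-1}P_k\Gamma_k)B_k\,H_1 .
\]
Since $\mathcal G$ is bounded and $T_k\ge1$, we have $\|\Gamma_k^{-1}P_k\Gamma_k\|\le e^{-jT_k/4}$ for large $j$. This proves \eqref{eq:invariant} at stage $k+1$.

\paragraph{Complexity.}
Fix a large $j$. The point $F_k(0)=D_{t_k}(H_k(0))$ lies in $E$ and has height $f^\star+\Ocal(t_k)$. So the first query of stage $k$ has suboptimality
\[
\Ocal(t_k)=\Ocal\big(\exp(-j^2(1+j^{-2})^{k-1})\big).
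\]
Thus $\Ocal(\log\log(1/\eps))$ stages suffice. The frames $F_k=D_{t_k}H_k$ are bounded, so Lemma~\ref{lem:root} applies with the same constant at every stage. Stage $k$ costs $\Ocal(|\mathcal Q_j|\log(2+jT_k))=\Ocal(k)$ calls. Summing over the stages proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:universal}}

Among the first $K$ calls, thread $r$ receives at least $\lfloor K/2^r\rfloor$. Thread $1$ gives (i). Theorem~\ref{thm:zoom}, applied to one large $j$, gives (iv).

Epoch $i$ of restarted {\ohm} uses at most $2^i+\Ocal(i)$ calls and has $\Lambda=\Ocal(i)$. So once such a thread has made a large number $K'$ of calls, it has completed an epoch with $2^i\ge K'/8$.

For (iii), fix $j>1/c$. In all late epochs, the modulus $t^{1/j}$ satisfies the hypotheses of Theorem~\ref{thm:ohm}(ii) with $\sigma=1$. Epoch $i$ then reaches an accuracy $\eps$ with $\log_2\log(1/\eps)\ge2^i/(12Nj)$. This proves (iii).

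For (ii), fix $j$ with $\exp(-16^j)\le(4N)^{-2}$. The constant modulus $\exp(-16^j)$ is valid in all late epochs. By \eqref{eq:count} and Lemma~\ref{lem:mistakes}, epoch $i$ then reaches an accuracy $\eps$ with $\log(1/\eps)\ge16^j2^i/(4N)$. Thread $3j$ receives a fraction $8^{-j}$ of the calls, so
\[
\liminf_{K\to\infty}\frac{\log(1/\eps_K)}K\ge\frac{2^j}{32N}.
\]
Letting $j\to\infty$ proves (ii). \qed

\end{document}
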